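\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\newcommand{\PP}{\mathbb P}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\unit}{\mathbf 1}
\newcommand{\sym}[1]{\mathfrak S_{#1}}

\numberwithin{equation}{subsection}

\begin{document}

\title[Finite Filtrations on Chow Groups in Families]{Finite Filtrations on Chow Groups in Families and the Conservation Conjecture with Finite Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

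\begin{abstract}
For every prime $p$, we construct a smooth family of Chow motives with $\Z/p$-coefficients over a connected complex curve, which is zero on one fibre and non-zero on the very general fibre. Thus Ayoub's conservation conjecture is false with finite coefficients, even for pure motives with good reduction. The motive is cut out from a power of an explicit pencil of surfaces in $\PP^{3}$. We also show that the existence of a finite filtration of Bloch-Beilinson type on the Chow groups modulo $p$ is not invariant under deformation. All the powers of the special fibre admit such a filtration. The large powers of the very general fibre admit none, for any cohomology theory which is constant along the pencil.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that, with finite coefficients, neither the vanishing of a Chow motive nor the existence of a filtration of Bloch-Beilinson type is preserved in smooth projective families.

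In \cite{Pelaez}, Pelaez constructs a finite functorial filtration on the Chow groups with coefficients in any ring, in particular in $\Z/p$. The conjectural Bloch-Beilinson-Murre filtration \cite{Beilinson}, \cite{Bloch}, \cite{Murre}, \cite{Jannsen} has one more essential property: the action of a correspondence on its graded pieces depends only on its cohomology class. This forces a motive without cohomology to be zero. Since cohomology is locally constant, a smooth family of motives which vanishes on one fibre should then vanish on all of them. The last statement makes no reference to cohomology. It is the case of pure motives with good reduction in Ayoub's \emph{conservation conjecture} \cite{Ayoub1}, which predicts that the motivic nearby cycles functor is conservative with rational coefficients. Ayoub shows that his conjecture implies the Schur finiteness of all motives, by deforming a general hypersurface to a special one whose motive is known.

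With $\Z/p$-coefficients, this very deformation argument has a false conclusion. Our method is as follows. A smooth surface $S\subset \PP^{3}$ has only even cohomology, of total rank $b$ say. So, following Kimura \cite{Kimura}, one expects the relation:
\[ \sum_{\sigma \in \sym{b+1}}\mathrm{sgn}(\sigma)\,\sigma =0 \qquad \text{on } M(S)^{\otimes (b+1)}. \]
We prove it with $\Zp$-coefficients for the Fermat surfaces of degree prime to $p$. On the other hand, we specialize a general surface of the same degree to a smooth surface in characteristic $p$ which carries regular $1$-forms. The even Hodge cohomology of that surface has dimension greater than $b$, so the relation fails. Finally, a Young symmetrizer whose hook lengths are prime to $p$ turns the relation into the vanishing of a motive.

Several ingredients come from earlier work. Regular $1$-forms on inseparable covers of the plane were found by Lang \cite{Lang}. The use of forms in characteristic $p$ as obstructions in characteristic zero is due to Koll\'ar \cite{Kollar}, and for algebraic cycles to Totaro \cite{Totaro}. With rational coefficients, the splitting of Fermat motives into invertible ones is known, see \cite{SK}, \cite{OY}. The closest earlier phenomenon we know of is the theorem of Hassett-Pirutka-Tschinkel \cite{HPT}, by which a reduced \emph{birational} motive may vanish on some fibres of a family and not on others. There the Chow motives of the fibres do not vanish; they only become divisible by the Lefschetz motive.

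The paper is organized as follows. In \S \ref{sec.mainres} we state the main results and deduce them from the later sections. In \S \ref{subsec.not}-\ref{subsec.recall} we set up the notation and recall the published results that we need. In \S \ref{sec.tensor} we construct the projector and study sums of invertible motives, see \ref{prop.young}, \ref{prop.lines}. In \S \ref{sec.fermat} we treat the special fibre, see \ref{thm.fermat}. In \S \ref{sec.general} we treat the general fibre, see \ref{prop.forms}, \ref{thm.nonvanishing}.

\subsection{Main Results} \label{sec.mainres}

Fix a prime $p$, and a positive integer $n$ such that the largest power $q$ of $p$ dividing $n$ satisfies $q\geq 7$. One value of $n$ can serve any given finite set of primes. We put:
\[ d=n+1,\qquad b=d^{3}-4d^{2}+6d,\qquad m=(p-1)(b+1)(b+2)/2. \]
Thus $b$ is the Euler characteristic of a smooth surface of degree $d$ in $\PP^{3}$. Consider the pencil:
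\begin{align} \label{eq.pencil}
S_{t}:\quad x_{0}^{d}+x_{1}^{d}+x_{2}^{d}+(1-t)x_{3}^{d}+t\,(x_{0}x_{3}^{n}+x_{0}^{n-1}x_{1}x_{2})=0.
\end{align}
Let $B\subset \mathbb A^{1}_{\C}$ be the open set where $S_{t}$ is smooth, and let $\mathcal S\rightarrow B$ be the corresponding family. The fibre $S_{0}$ is the Fermat surface.

We will say that an element $t$ of a field of characteristic zero is \emph{$p$-close to $1$} if $|t-1|<1$ for some embedding of $\Q(t)$ in $\overline{\Q}_{p}$. This holds for every $t$ which is transcendental over $\Q$, and for every integer $t\equiv 1 \pmod p$. We will write $R$ for $\Z/p$ or $\Zp$.

\begin{thm} \label{mainthm1}
The relative Chow motive of the $m$-th fibre power of $\mathcal S\rightarrow B$, with $R$-coefficients, has a direct summand $P$ such that:
\begin{enumerate}
\item \label{mainthm1.1} $P_{0}=0$.
\item \label{mainthm1.2} If $t\in B(\C)$ is $p$-close to $1$, then $P_{t}^{\otimes r}\neq 0$ for every $r\geq 1$.
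\item \label{mainthm1.3} The generic fibre of $P$ is non-zero over every field containing $\C(B)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $e\in \Zp[\sym{m}]$ be the idempotent constructed in \ref{prop.young}. It acts on the fibre power by permutation of the factors, and we define $P$ to be its image. We obtain \eqref{mainthm1.1} by combining \ref{thm.fermat}\eqref{thm.fermat.1} and \ref{prop.young}\eqref{prop.young.1}. The other two claims follow from \ref{thm.nonvanishing}, since the coordinate function of $B$ is transcendental over $\Q$.
\end{proof}

Let $DM(-,R)$ denote the triangulated category of motives with $R$-coefficients for the Nisnevich topology \cite{Voevodsky}, \cite{CD}. Let $\Psi :DM(\C(B),R)\rightarrow DM(\C,R)$ be Ayoub's nearby cycles functor at $0\in B$ \cite[\S 3.5]{Ayoub2}.

\begin{cor} \label{maincor}
The functor $\Psi$ is not conservative. It annihilates a Chow motive with good reduction which is non-zero over the algebraic closure of $\C((t))$.
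\end{cor}
\begin{proof}
Let $i$ and $j$ be the inclusions in $B$ of the point $0$ and of the generic point. The natural map $i^{\ast}\rightarrow \Psi j^{\ast}$ is invertible on the unit object, and nearby cycles commute with smooth inverse images and projective direct images \cite[\S 3.5]{Ayoub2}. Hence this map is invertible on the motive of a smooth projective $B$-scheme, and on its direct summands. Thus $\Psi j^{\ast}P\cong P_{0}=0$. Since Chow motives embed fully faithfully in $DM$ \cite{Voevodsky}, the result follows from \ref{mainthm1}\eqref{mainthm1.3}.
\end{proof}

By a \emph{cohomology theory} we will mean any additive symmetric monoidal functor $H$, defined on the tensor category of Chow motives with $R$-coefficients generated by the surfaces $S_{t}$. Singular cohomology is an example, since these surfaces have torsion free cohomology.

\begin{defi} \label{def.BB}
Let $Y$ be a power of some $S_{t}$. A filtration $CH^{\ast}(Y)_{R}=F^{0}\supseteq F^{1}\supseteq \cdots$ is \emph{of Bloch-Beilinson type for $H$} if it is stable under $\End(M(Y))$, and $\gamma F^{i}\subseteq F^{i+1}$ for every $i$ and every $\gamma \in \End(M(Y))$ with $H(\gamma)=0$.
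\end{defi}

\begin{thm} \label{mainthm2}
\begin{enumerate}
\item \label{mainthm2.1} For every $r\geq 1$, the group $CH^{\ast}(S_{0}^{r})_{R}$ admits a finite filtration of Bloch-Beilinson type for singular cohomology.
\item \label{mainthm2.2} Let $t\in B(\C)$ be $p$-close to $1$, and $r\geq 2m$. Let $H$ be any cohomology theory with $H(S_{t})\cong H(S_{0})$. Then no filtration of Bloch-Beilinson type for $H$ on $CH^{\ast}(S_{t}^{r})_{R}$ is finite, or even separated.
\end{enumerate}
\end{thm}
\begin{proof}
\eqref{mainthm2.1}: Let $I\subseteq \End(M(S_{0}^{r}))$ be the ideal of correspondences which act as zero on cohomology. The filtration $F^{i}=I^{i}\cdot CH^{\ast}(S_{0}^{r})_{R}$ is of Bloch-Beilinson type, and it is finite by \ref{thm.fermat}\eqref{thm.fermat.2}.

\eqref{mainthm2.2}: Let $e_{t}$ be the projector defining $P_{t}$. An isomorphism $H(S_{t})\cong H(S_{0})$ induces an $\sym{m}$-equivariant isomorphism between the $m$-th tensor powers. Since $e_{0}=0$, we deduce that $H(e_{t})=0$. Write $S_{t}^{r}=S_{t}^{m}\times S_{t}^{m}\times S_{t}^{r-2m}$, and consider the cycle $z=e_{t}\times [S_{t}^{r-2m}]$ and the correspondence $\gamma =1\otimes e_{t}\otimes 1$. Then $H(\gamma)=0$, and $\gamma z=z$ because $e_{t}$ is idempotent. Thus $z$ belongs to every $F^{i}$. But $z\neq 0$ by \ref{mainthm1}\eqref{mainthm1.2}.
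\end{proof}

In particular, no finite filtration on the Chow groups modulo $p$ of complex varieties, such as the one in \cite{Pelaez}, can satisfy the Bloch-Beilinson axiom for a Weil cohomology whose Betti numbers are constant in smooth projective families.

Conservation also fails in mixed characteristic, at primes which are invertible in the coefficients.

\begin{thm} \label{mainthm3}
Let $\ell$ be a prime not dividing $pd$, and let $t$ be an integer with $t\equiv 0\pmod \ell$ and $t\equiv 1\pmod p$. Then $P_{t}$ is a Chow motive over $\Q$ with good reduction at $\ell$. It is non-zero over $\overline{\Q}_{\ell}$, and its reduction to $\overline{\mathbb F}_{\ell}$ is zero.
\end{thm}
\begin{proof}
Modulo $\ell$, both $S_{t}$ and $S_{0}$ reduce to the Fermat surface, which is smooth. So $P_{t}$ and $P_{0}$ have the same reduction. It is zero by \ref{mainthm1}\eqref{mainthm1.1}, \ref{rmk.fields} and \ref{thm.spec}. The non-vanishing follows from \ref{thm.nonvanishing}.
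\end{proof}

For example, one may take $p=n=7$, $\ell =3$ and $t=15$.

Our methods do not decide the conservation conjecture, or the Bloch-Beilinson-Murre conjecture, with rational coefficients. Both predict that the $\Zp$-motive $P_{t}$ is torsion, and we cannot prove this. We also do not know whether $M(S_{t})$ is annihilated modulo $p$ by some larger Young symmetrizer.

\subsection{Definitions and Notation} \label{subsec.not}

For a commutative ring $A$ we will write $CH^{\ast}(Y)_{A}=CH^{\ast}(Y)\otimes A$. We use covariant Chow motives with $A$-coefficients. They form a rigid, idempotent complete tensor category with unit $\unit$ and $\End(\unit)=A$. We will write $M(Y)$ for the motive of a smooth projective variety $Y$, $N^{\vee}$ for the dual of a motive $N$, and $\tau$ for the symmetry of $N\otimes N$.

The symmetric group $\sym{r}$ acts on $N^{\otimes r}$. For $N=M(Y)$ it acts through the graphs of the permutations of $Y^{r}$. We put $\Alt_{r}=\sum_{\sigma\in \sym{r}}\mathrm{sgn}(\sigma)\sigma$.

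Let $\Lambda$ be the localization of $\Z[e^{2\pi i/d}]$ at a prime above $p$. Since $p\nmid d$, it is a discrete valuation ring with uniformizer $p$. It is faithfully flat over $\Zp$.

\begin{rmk} \label{rmk.fields}
Let $Y$ be a variety over a field $K$. A class in $CH^{\ast}(Y)_{A}$ which vanishes over some extension of $K$ vanishes over a finite extension. Indeed, the rational equivalence is defined over a smooth $\overline K$-algebra of finite type, and we may restrict it to a closed point.
\end{rmk}

\subsection{Reduction to positive characteristic} \label{subsec.recall}

Let $\mathcal O$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. We will use the following three results.

\begin{thm}[{see \cite[\S 20.3]{Fulton}}] \label{thm.spec}
Let $\mathcal X$ be a projective $\mathcal O$-scheme. There is a homomorphism $CH_{\ast}(\mathcal X_{K})\rightarrow CH_{\ast}(\mathcal X_{k})$ which maps $[\mathcal V_{K}]$ to $[\mathcal V_{k}]$, for every integral closed subscheme $\mathcal V\subseteq \mathcal X$ flat over $\mathcal O$.
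\end{thm}

\begin{thm}[{see \cite{Artin}}] \label{thm.artin}
Let $\mathcal X$ be a flat projective family of surfaces over $\mathcal O$. Assume that $\mathcal X_{K}$ is smooth and that $\mathcal X_{k}$ has only rational double points. After a finite extension of $K$, there is a proper morphism $\mathcal Y\rightarrow \mathcal X$ from an algebraic space smooth over $\mathcal O$, which is an isomorphism away from the singular points of $\mathcal X_{k}$ and whose special fibre is the minimal resolution of $\mathcal X_{k}$.
\end{thm}

For a smooth projective $k$-variety $Y$, we will write $\Hdg(Y)=\oplus_{i,j}H^{j}(Y,\Omega^{i}_{Y})$. It is the sum of two subspaces $\Hdg^{+}(Y)$ and $\Hdg^{-}(Y)$, where $i+j$ is respectively even and odd.

\begin{thm}[{see \cite[\S 3]{CR}}] \label{thm.hodge}
There is an additive map $CH^{\dim Y}(Y\times Y)\rightarrow \End_{k}(\Hdg(Y))$ which sends the graph of an automorphism $g$ to $(g^{-1})^{\ast}$.
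\end{thm}

\section{Young Projectors and Invertible Motives} \label{sec.tensor}

\subsection{The projector}

The element $\Alt_{b+1}$ cannot be normalized to an idempotent over $\Zp$. We replace it with a Young symmetrizer attached to a $p$-core.

\begin{prop} \label{prop.young}
There is an idempotent $e\in \Zp[\sym{m}]$ with the following properties:
\begin{enumerate}
\item \label{prop.young.1} If $N$ is a motive with $R$-coefficients and $\Alt_{b+1}=0$ on $N^{\otimes (b+1)}$, then $e=0$ on $N^{\otimes m}$.
\item \label{prop.young.2} If $V$ is a vector space of finite dimension greater than $b$ over a field of characteristic $p$, then $e\neq 0$ on $V^{\otimes m}$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the Young diagram with $b+1$ rows whose $i$-th row, counted from the shortest, has $(p-1)i$ boxes. It has $m$ boxes. Take the box in row $i$ and column $j$, and define $s$ by $(p-1)(s-1)<j\leq (p-1)s$. Its arm has length $(p-1)i-j$ and its leg has length $i-s$. So its hook length is:
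\[ p(i-s)+\bigl((p-1)s-j+1\bigr). \]
The second summand lies between $1$ and $p-1$. Hence the product $h$ of all the hook lengths is prime to $p$. The Young symmetrizer $c\in \Z[\sym{m}]$ of the diagram satisfies $c^{2}=hc$ \cite[4.12 and 4.26]{FH}. We put $e=c/h$.

\eqref{prop.young.1}: By definition, $c$ is a multiple of the antisymmetrizer of the first column, which has $b+1$ boxes.

\eqref{prop.young.2}: Let $L$ be a free $\Zp$-module of rank $\dim V$. Then $e(L^{\otimes m})\otimes \Q\neq 0$, since the number of rows is at most the rank of $L$ \cite[Thm.\,6.3]{FH}. Thus $e(L^{\otimes m})$ is a non-zero direct summand of $L^{\otimes m}$, and it remains non-zero modulo $p$.
\end{proof}

\subsection{Sums of lines}

In this subsection the base field is $\C$ and the coefficient ring is $\Lambda$.

\begin{defi}
A non-zero motive $N$ is an \emph{even line} (resp.\ an \emph{odd line}) if $\tau=1$ (resp.\ $\tau =-1$) on $N\otimes N$.
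\end{defi}

\begin{lem} \label{lem.line}
Let $N$ be a line. Then $N\otimes N^{\vee}\cong \unit$. Hence $\End(N)=\Lambda$, and the reduction of $N$ modulo $p$ has endomorphism ring $\Lambda/p$. The cohomology of $N$ has rank one, in a degree whose parity is that of $N$.
\end{lem}
\begin{proof}
Duality in the second factor gives a bijection $\End(N\otimes N)\cong \End(N\otimes N^{\vee})$. It preserves the identity, and maps $\tau$ to the composition $N\otimes N^{\vee}\rightarrow \unit \rightarrow N\otimes N^{\vee}$ of the evaluation and the coevaluation. Since $\tau =\pm 1$, we deduce that $N\otimes N^{\vee}$ is a direct summand of $\unit$. It is non-zero because $N\neq 0$, so it is equal to $\unit$. Thus the cohomology of $N$, with coefficients in the fraction field of $\Lambda$, is one-dimensional. If it lies in degree $i$, then $\tau$ acts on its square by $(-1)^{i}$.
\end{proof}

In particular, a tensor product of lines is a line. The Tate motives are even lines.

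\begin{prop} \label{prop.lines}
Let $M=N_{1}\oplus \cdots \oplus N_{r}$ be a sum of lines.
\begin{enumerate}
\item \label{prop.lines.1} Every direct summand of $M$ is a sum of lines.
\item \label{prop.lines.2} If all the $N_{i}$ are even, then $\Alt_{r+1}=0$ on $M^{\otimes (r+1)}$.
\item \label{prop.lines.3} With coefficients in $\Lambda$ or in $\Lambda/p$, the ideal $I\subseteq \End(M)$ of maps which are zero on cohomology satisfies $I^{r}=0$.
\end{enumerate}
\end{prop}
\begin{proof}
\eqref{prop.lines.1}: The rings $\End(N_{i})$ are local by \ref{lem.line}, so this is the Krull-Schmidt theorem.

\eqref{prop.lines.2}: In a summand $N_{i_{0}}\otimes \cdots \otimes N_{i_{r}}$ two of the indices coincide. The transposition $\sigma$ of the two corresponding factors acts on this summand as the identity. Since $\Alt_{r+1}=\alpha(1-\sigma)$, where $\alpha$ is the sum of the even permutations, we conclude that $\Alt_{r+1}$ vanishes on the summand.

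\eqref{prop.lines.3}: A matrix entry of a product of $r$ elements of $I$ is a sum of compositions $N_{i_{0}}\rightarrow N_{i_{1}}\rightarrow \cdots \rightarrow N_{i_{r}}$, where every arrow is zero on cohomology. Two of the indices coincide, so a part of the composition is an endomorphism of some $N_{i}$. By \ref{lem.line} it is a scalar. The cohomology of $N_{i}$ has rank one over $\Lambda$, so it is also non-zero over the field $\Lambda/p$. In both cases the scalar must vanish.
\end{proof}

\section{The Special Fibre} \label{sec.fermat}

We keep the base field $\C$ and the coefficient ring $\Lambda$.

\subsection{The Fermat curve}

Let $C\subset \PP^{2}$ be the curve $x_{0}^{d}+x_{1}^{d}+x_{2}^{d}=0$. The following argument is a geometric form of the classical proof that the $L$-function of a Jacobi sum has degree one. It is important for us that it divides only by $d$.

\begin{prop} \label{prop.curve}
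The motive $M(C)$ is a sum of lines.
\end{prop}
\begin{proof}
The group $G=\mu_{d}^{3}/\mu_{d}$ acts on $\PP^{2}$ and preserves $C$. Its order $d^{2}$ is invertible in $\Lambda$, so $M(C)=\oplus_{\chi}N_{\chi}$, where $G$ acts on $N_{\chi}$ through the character $\chi$. For the trivial character, $N_{\chi}\cong M(C/G)=M(\PP^{1})$ is a sum of two Tate motives. Thus, it suffices to show that $\tau =-1$ on $N_{\chi}\otimes N_{\chi}$ when $\chi \neq 1$.

At most one coordinate vanishes at a point of $C$. So we have a morphism:
\[ \pi :C\times C\rightarrow \PP^{2},\qquad (x,y)\mapsto (x_{0}y_{0}:x_{1}y_{1}:x_{2}y_{2}). \]
Since $\pi^{\ast}\mathcal O(1)=\mathcal O(1,1)$, it is finite of degree $2d^{2}$. It is invariant under the group $\Gamma$ generated by $\tau$ and by the pairs $(g,g^{-1})$, $g\in G$. This group has order $2d^{2}$ and acts faithfully. Hence $\pi$ is a Galois cover with group $\Gamma$, and as correspondences:
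\[ \pi^{\ast}\pi_{\ast}=\sum_{\gamma \in \Gamma}\gamma. \]
The pairs $(g,g^{-1})$ act trivially on $N_{\chi}\otimes N_{\chi}$, so the right hand side restricts to $d^{2}(1+\tau)$.

On the other hand, $\pi \circ (g,1)=g\circ \pi$, and $g$ acts as the identity on $M(\PP^{2})$. Thus $\chi(g)\pi_{\ast}=\pi_{\ast}$ on $N_{\chi}\otimes N_{\chi}$. Summing over $g\in G$, we deduce that $\pi_{\ast}$ vanishes on $N_{\chi}\otimes N_{\chi}$. Therefore $1+\tau =0$.
\end{proof}

\subsection{The Fermat surface}

\begin{thm} \label{thm.fermat}
The motive $M(S_{0})$ with $\Lambda$-coefficients is a sum of $b$ even lines. With $R$-coefficients, the following hold:
\begin{enumerate}
\item \label{thm.fermat.1} $\Alt_{b+1}=0$ on $M(S_{0})^{\otimes (b+1)}$.
\item \label{thm.fermat.2} For every $r\geq 1$, the endomorphisms of $M(S_{0}^{r})$ which are zero on cohomology form a nilpotent ideal.
\end{enumerate}
\end{thm}
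\begin{proof}
Let $\epsilon^{d}=-1$. Following \cite{SK}, consider the rational map:
\[ C\times C\dashrightarrow S_{0},\qquad (x,y)\mapsto \Bigl(\frac{x_{0}}{x_{2}}:\frac{x_{1}}{x_{2}}:\epsilon \frac{y_{0}}{y_{2}}:\epsilon \frac{y_{1}}{y_{2}}\Bigr). \]
Its general fibre is an orbit of $\mu_{d}$, so it is dominant of degree $d$. It becomes a morphism on a surface $V$ obtained from $C\times C$ by blowing up points. Since $d$ is invertible in $\Lambda$, the motive $M(S_{0})$ is a direct summand of $M(V)$. Now, $M(V)$ is the sum of $M(C)\otimes M(C)$ and of Tate motives. By \ref{prop.curve} and \ref{prop.lines}\eqref{prop.lines.1}, we deduce that $M(S_{0})$ is a sum of lines. The cohomology of $S_{0}$ is even and has rank $b$. Hence, by \ref{lem.line} there are $b$ lines and all of them are even.

With coefficients in $\Lambda$ or $\Lambda/p$, both claims now follow from \ref{prop.lines}. They descend to $R$, because $\Lambda \otimes R$ is faithfully flat over $R$.
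\end{proof}

\section{The General Fibre} \label{sec.general}

Throughout this section $k=\overline{\mathbb F}_{p}$. Let $Z\subset \PP^{3}_{k}$ be the member $t=1$ of the pencil \eqref{eq.pencil}:
\[ Z:\quad F=x_{0}^{d}+x_{1}^{d}+x_{2}^{d}+x_{0}x_{3}^{n}+x_{0}^{n-1}x_{1}x_{2}=0. \]
Recall that $n=0$ and $d=1$ in $k$. In the chart $x_{0}=1$, with coordinates $x,y,z$, the equation is:
\[ z^{n}+f(x,y)=0,\qquad f=1+x^{d}+y^{d}+xy. \]
We have $f_{x}=x^{n}+y$ and $f_{y}=y^{n}+x$.

\subsection{A surface with regular one-forms}

\begin{lem} \label{lem.sing}
The surface $Z$ has at most $n^{3}/q$ singular points. They lie in the chart $x_{0}=1$, and they are rational double points.
\end{lem}
\begin{proof}
On the plane $x_{0}=0$, the derivatives of $F$ with respect to $x_{0},x_{1},x_{2}$ are $x_{3}^{n},x_{1}^{n},x_{2}^{n}$. So $Z$ is smooth along this plane.

In the chart $x_{0}=1$, a point $(\alpha,\beta,\gamma)\in Z$ is singular exactly when $(\alpha,\beta)$ is a critical point of $f$. Then $\beta =-\alpha^{n}$ and $\alpha+(-\alpha^{n})^{n}=0$, so there are at most $n^{2}$ critical points. The polynomial $z^{n}+f(\alpha,\beta)$ is a $q$-th power, so it has at most $n/q$ distinct roots. This gives the bound.

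We observe that $\binom{d}{2}=n(n+1)/2$ vanishes in $k$, also for $p=2$, since then $8\mid n$. Hence the quadratic part of $f$ at $(\alpha,\beta)$ is $(x-\alpha)(y-\beta)$. Thus $f-f(\alpha,\beta)=uv$ for suitable formal coordinates $u,v$ in the plane. After multiplying $v$ by a unit, the completed local equation of $Z$ becomes $uv=(z-\gamma)^{s}$, where $s$ is the multiplicity of the root $\gamma$. This is a singularity of type $A_{s-1}$.
\end{proof}

In particular $Z$ is normal and irreducible. Let $\widetilde Z$ be its minimal resolution. The next result is a variant of Lang's observation in \cite{Lang}.

\begin{prop} \label{prop.forms}
We have:
\[ \dim H^{0}(\widetilde Z,\Omega^{1})\geq \frac{n^{3}-n}{6}-\frac{n^{3}}{q}>0. \]
\end{prop}
\begin{proof}
The differentials of $k(Z)$ are generated by $dx,dy,dz$, with the single relation $f_{x}dx+f_{y}dy=0$. Hence the following rational form is non-zero:
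\[ \eta =\frac{dx}{f_{y}}=-\frac{dy}{f_{x}}. \]
Let $g\in k[x,y,z]$ be a polynomial of degree at most $n-2$ which vanishes at the singular points of $Z$. We claim that $g\eta$ is regular on $\widetilde Z$. Since $\widetilde Z$ is smooth, it suffices to check this at the generic point of every curve. There are three cases.

At a smooth point of $Z$ in the chart $x_{0}=1$, one of $f_{x},f_{y}$ is invertible. So $\eta$ is regular there.

The curve $x_{0}=0$ is given by $x_{1}^{d}+x_{2}^{d}=0$. At its generic points $w=1/x$ and $z/x$ are regular, and $y'=y/x$ is invertible. We have:
\[ \eta =-\frac{w^{n-2}\,dw}{w^{n-1}+y'^{\,n}}. \]
The denominator is invertible and $w^{n-2}g$ is regular. So $g\eta$ is regular.

Finally, consider an exceptional curve. Since $df_{y}=dx$, we have $\eta =df_{y}/f_{y}$. Thus $\eta$ has at most a simple pole along any curve. But $g$ vanishes along the exceptional curve, which proves the claim.

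The polynomials of degree at most $n-2$ form a space of dimension $\binom{n+1}{3}=(n^{3}-n)/6$, which injects in $k(Z)$. By \ref{lem.sing} we have imposed at most $n^{3}/q$ conditions. The difference is positive because $n\geq q\geq 7$.
\end{proof}

\begin{cor} \label{cor.even}
We have $\dim \Hdg^{+}(\widetilde Z)>b$.
\end{cor}
\begin{proof}
By Riemann-Roch and Noether's formula:
\[ \dim \Hdg^{+}(\widetilde Z)-\dim \Hdg^{-}(\widetilde Z)=c_{2}(\widetilde Z)=12\chi(\mathcal O_{\widetilde Z})-K_{\widetilde Z}^{2}. \]
Since $Z$ has only rational double points, $\chi(\mathcal O_{\widetilde Z})$ and $K_{\widetilde Z}^{2}$ are the same as for a smooth surface of degree $d$. Hence the difference is $b$. By \ref{prop.forms}, $\Hdg^{-}(\widetilde Z)\neq 0$.
\end{proof}

\subsection{Non-vanishing of the projector}

\begin{thm} \label{thm.nonvanishing}
Let $L$ be a field of characteristic zero. Let $t\in L$ be $p$-close to $1$, and assume that $S_{t}$ is smooth. Then for every $r\geq 1$, the idempotent $e^{\otimes r}$ is non-zero on the motive $M(S_{t})^{\otimes mr}$ over $L$, with $R$-coefficients.
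\end{thm}
\begin{proof}
It suffices to consider $R=\Z/p$. Assume that $e^{\otimes r}$ is zero. By \ref{rmk.fields}, it is zero over a finite extension of $\Q(t)$. Since $t$ is $p$-close to $1$, we may embed this extension in the fraction field $K$ of a complete discrete valuation ring $\mathcal O$ with residue field $k$, in such a way that $t\in \mathcal O$ reduces to $1$. Then \eqref{eq.pencil} defines a flat projective $\mathcal O$-scheme with generic fibre $S_{t}$ and special fibre $Z$.

Combining \ref{lem.sing} and \ref{lem.relations}, we deduce that $e^{\otimes r}=0$ on $M(\widetilde Z)^{\otimes mr}$ with $\Z/p$-coefficients. Since $p=0$ in $k$, it follows from \ref{thm.hodge} that $e^{\otimes r}$ acts as zero on $\Hdg(\widetilde Z^{mr})$. By the K\"unneth formula, this space contains $V^{\otimes mr}$ with $V=\Hdg^{+}(\widetilde Z)$. The symmetric group permutes the factors of this subspace without signs. Hence $e=0$ on $V^{\otimes m}$. This contradicts \ref{cor.even} and \ref{prop.young}\eqref{prop.young.2}.
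\end{proof}

\subsection{Auxiliary results}

The simultaneous resolution in \ref{thm.artin} need not be a scheme. The following lemma lets us use it without intersection theory on algebraic spaces.

\begin{lem} \label{lem.relations}
Let $\mathcal X$ be as in \ref{thm.artin}, with geometrically connected fibres, and let $Y$ be the minimal resolution of $\mathcal X_{k}$. If $\alpha \in (\Z/p)[\sym{r}]$ is zero on $M(\mathcal X_{K})^{\otimes r}$, then it is zero on $M(Y)^{\otimes r}$.
\end{lem}
\begin{proof}
We may enlarge $K$, and choose $\mathcal Y\rightarrow \mathcal X$ as in \ref{thm.artin}. By \cite[I, 5.7.12]{RG}, a proper morphism of Noetherian algebraic spaces which is an isomorphism over an open subset is dominated by a blow-up with centre outside this subset. Thus there is a blow-up $\mathcal X'\rightarrow \mathcal X$, with centre supported at the singular points of $\mathcal X_{k}$, which factors through $\mathcal Y$. It is a flat projective $\mathcal O$-scheme with generic fibre $\mathcal X_{K}$. On the special fibres we obtain a proper morphism of schemes $\rho :\mathcal X'_{k}\rightarrow Y$. This is an isomorphism over a dense open subset of $Y$, so $\rho_{\ast}[\mathcal X'_{k}]=[Y]$.

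We apply \ref{thm.spec} to the $2r$-th fibre power of $\mathcal X'$ over $\mathcal O$, and consider the composition:
\[ CH_{2r}(\mathcal X_{K}^{2r})\longrightarrow CH_{2r}\bigl((\mathcal X'_{k})^{2r}\bigr)\xrightarrow{\ (\rho^{2r})_{\ast}\ } CH_{2r}(Y^{2r}). \]
Let $\sigma \in \sym{r}$. Its graph over $\mathcal O$ is isomorphic to $\mathcal X'^{r}$. It is flat with integral generic fibre, and hence integral. So the first arrow maps the graph of $\sigma$ to the direct image of $[\mathcal X'_{k}]\times \cdots \times [\mathcal X'_{k}]$ by $(1,\sigma)$. The second arrow maps this cycle to the direct image of $[Y]\times \cdots \times [Y]$ by $(1,\sigma)$, which is the graph of $\sigma$ on $Y^{r}$. The composition is additive, so the result follows by reducing modulo $p$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Artin}
M.~Artin.
\newblock Algebraic construction of {B}rieskorn's resolutions.
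\newblock {\em J. Algebra}, 29:330--348, 1974.

\bibitem{Ayoub1}
J.~Ayoub.
\newblock The motivic vanishing cycles and the conservation conjecture.
\newblock In {\em Algebraic cycles and motives, {V}ol.~1}, volume 343 of {\em London Math. Soc. Lecture Note Ser.}, pages 3--54. Cambridge Univ. Press, 2007.

\bibitem{Ayoub2}
J.~Ayoub.
\newblock Les six op\'erations de {G}rothendieck et le formalisme des cycles \'evanescents dans le monde motivique. {II}.
\newblock {\em Ast\'erisque}, (315), 2007.

\bibitem{Beilinson}
A.~A. Beilinson.
\newblock Height pairing between algebraic cycles.
\newblock In {\em {$K$}-theory, arithmetic and geometry}, volume 1289 of {\em Lecture Notes in Math.}, pages 1--25. Springer, 1987.

\bibitem{Bloch}
S.~Bloch.
\newblock {\em Lectures on algebraic cycles}.
\newblock Duke University Mathematics Series, IV, 1980.

\bibitem{CR}
A.~Chatzistamatiou and K.~R\"ulling.
\newblock Higher direct images of the structure sheaf in positive characteristic.
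\newblock {\em Algebra Number Theory}, 5(6):693--775, 2011.

\bibitem{CD}
D.-C. Cisinski and F.~D\'eglise.
\newblock Integral mixed motives in equal characteristic.
\newblock {\em Doc. Math.}, Extra volume (Merkurjev):145--194, 2015.

\bibitem{Fulton}
W.~Fulton.
\newblock {\em Intersection theory}.
\newblock Springer, second edition, 1998.

\bibitem{FH}
W.~Fulton and J.~Harris.
\newblock {\em Representation theory}, volume 129 of {\em Graduate Texts in Mathematics}.
\newblock Springer, 1991.

\bibitem{HPT}
B.~Hassett, A.~Pirutka, and Y.~Tschinkel.
\newblock Stable rationality of quadric surface bundles over surfaces.
\newblock {\em Acta Math.}, 220(2):341--365, 2018.

\bibitem{Jannsen}
U.~Jannsen.
\newblock Motivic sheaves and filtrations on {C}how groups.
\newblock In {\em Motives}, volume~55 of {\em Proc. Sympos. Pure Math.}, pages 245--302. Amer. Math. Soc., 1994.

\bibitem{Kimura}
S.-I. Kimura.
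\newblock Chow groups are finite dimensional, in some sense.
\newblock {\em Math. Ann.}, 331(1):173--201, 2005.

\bibitem{Kollar}
J.~Koll\'ar.
\newblock Nonrational hypersurfaces.
\newblock {\em J. Amer. Math. Soc.}, 8(1):241--249, 1995.

\bibitem{Lang}
W.~E. Lang.
\newblock Remarks on $p$-torsion of algebraic surfaces.
\newblock {\em Compositio Math.}, 52(2):197--202, 1984.

\bibitem{Murre}
J.~P. Murre.
\newblock On a conjectural filtration on the {C}how groups of an algebraic variety. {I}.
\newblock {\em Indag. Math. (N.S.)}, 4(2):177--188, 1993.

\bibitem{OY}
N.~Otsubo and T.~Yamazaki.
\newblock Motivic {G}auss and {J}acobi sums.
\newblock arXiv:2402.06072, 2024.

\bibitem{Pelaez}
P.~Pelaez.
\newblock Motivic birational covers and finite filtrations on {C}how groups.
\newblock arXiv:1410.0102, 2014.

\bibitem{RG}
M.~Raynaud and L.~Gruson.
\newblock Crit\`eres de platitude et de projectivit\'e.
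\newblock {\em Invent. Math.}, 13:1--89, 1971.

\bibitem{SK}
T.~Shioda and T.~Katsura.
\newblock On {F}ermat varieties.
\newblock {\em T\^ohoku Math. J.}, 31(1):97--115, 1979.

\bibitem{Totaro}
B.~Totaro.
\newblock Hypersurfaces that are not stably rational.
\newblock {\em J. Amer. Math. Soc.}, 29(3):883--891, 2016.

\bibitem{Voevodsky}
V.~Voevodsky.
\newblock Triangulated categories of motives over a field.
\newblock In {\em Cycles, transfers, and motivic homology theories}, volume 143 of {\em Ann. of Math. Stud.}, pages 188--238. Princeton Univ. Press, 2000.

\end{thebibliography}

\end{document}
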